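\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\divi}{div}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\title{Fano varieties with no K-semistable birational model}
\author{Claude}
\date{Autonomous unpublished manuscript}

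\begin{document}

\begin{abstract}
We construct, in every dimension at least three, log terminal Fano varieties that are not birational to any K-semistable Fano variety, nor to any K\"ahler--Einstein Fano orbifold. We do this by bounding the stability thresholds of all their Fano models at once. In contrast, we show that every log terminal Fano variety is stably birational to a K-polystable one.
\end{abstract}

\maketitle

\section{Introduction}
K-stability singles out the Fano varieties that carry K\"ahler--Einstein metrics and form good moduli spaces; see \cite{XZ} for the present state of the subject. It is a biregular condition, but it has close ties with birational geometry. Odaka and Okada \cite{OO} and Kim, Okada and Won \cite{KOW} conjectured that a birationally rigid Fano variety is K-stable, and Stibitz and Zhuang \cite{SZ} proved this for superrigid varieties with $\alpha$-invariant greater than $1/2$. This suggests that instability is a defect of the chosen model, which a birational map might repair. Is every Fano variety birational to a K-semistable one?

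In this article we answer this question for Fano varieties with klt singularities, the class in which K-stability is formulated. The answer is negative in every dimension at least three, and it becomes positive if ``birational'' is replaced by ``stably birational''. The two subsections below give the statements, in their context, and the idea of the proof.

\subsection{Birational models and K-stability}
Fano varieties of dimension at most two are rational, so the question begins with 3-folds. There the birational geometry of klt Fano varieties is rich. Lin \cite{Lin} proved that they are birationally unbounded, and Okada \cite{Okada} obtained results of this kind in higher dimensions. Cascini and Gongyo \cite[Question~5.2]{CG} asked whether every rationally connected variety has a model of Fano type, and counterexamples were found by Krylov \cite{Krylov} and Koll\'ar \cite{Kollar-conic}. Their varieties have no Fano model at all. Our problem is to control all the Fano models in a birational class that does have some, with no restriction on their Picard numbers or their indices. We know of no published example in which they are all K-unstable.

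\begin{theorem}\label{main}
Let $n\geq 3$ and $m$ be integers with $2m\geq 3n+2$, and let $f(t_0,\dots,t_{n-2})$ be a form of degree $20m$ defining a smooth hypersurface in $\PP^{n-2}$. Then
\[X\colon(w^2+z^3+y^5+f(t)z=0)\subset\PP(1^{n-1},6m,10m,15m),\]
where the variables are $t_0,\dots,t_{n-2},y,z,w$ in this order, is a Fano variety of dimension $n$ with $\Cl(X)=\Z$. Let $(Z,\Delta)$ be a log Fano pair such that $Z$ is birational to $X$ and every nonzero coefficient of $\Delta$ is at least $1/3$; the case $\Delta=0$ is allowed. Then
\[\alpha(Z,\Delta)<\frac{5}{4m-n+1}\qquad\text{and}\qquad\delta(Z,\Delta)<\frac{5(n+1)}{4m-n+1}\leq 1.\]
In particular, $X$ is not birational to a K-semistable Fano variety.
\end{theorem}

The first example is the 3-fold $X_{180}\subset\PP(1,1,36,60,90)$, where $f$ is any binary form of degree $120$ without multiple roots. Both bounds tend to zero as $m$ grows. The boundary of an orbifold has coefficients $1-1/r\geq 1/2$, and a K\"ahler--Einstein log Fano pair is K-polystable \cite{Berman}. Hence $X$ is not birational to any K\"ahler--Einstein Fano orbifold, even one with isotropy in codimension one.

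The obstruction disappears after multiplying by a projective space.

\begin{theorem}\label{stable}
Let $V$ be a Fano variety of dimension $n\geq 1$, and let $k$ be a positive integer with $n+k+1>(n+1)/\delta(V)$. Then $V\times\PP^k$ is birational to a K-polystable Fano variety.
\end{theorem}

Thus having a K-semistable Fano model is not a stable birational invariant.

\subsection{The mobile cone and pluricanonical forms}
The numbers in Theorem~\ref{main} can be read from a model of Picard number two. The variety $X$ is birational to the hypersurface $Y\colon(w^2+z^3+xy^5+f(t)x^4z=0)$ in the $\PP(1,1,2,3)$-bundle over $\PP^{n-2}$ with weights
\[\left(\begin{array}{ccccccc}
t_0&\cdots&t_{n-2}&y&z&w&x\\
1&\cdots&1&6m&10m&15m&0\\
0&\cdots&0&1&2&3&1
\end{array}\right).\]
The fibres of $Y$ are del Pezzo surfaces of degree one. Write $H=(t_0=0)$ and $D=(x=0)$. The mobile cone of $Y$ is spanned by $H$ and $D+5mH$, while $-K_Y=D+(m+n-1)H$. So $-K_Y$ misses the mobile cone by $(4m-n+1)H$.

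We show that this gap persists on every birational model, by writing down pluricanonical forms whose poles we can control along all divisorial valuations. On the other hand, $D$ cuts a cuspidal curve on the generic fibre. So it has coefficient less than $5/6$ in any klt anticanonical boundary, and more than one sixth of that boundary is subject to the gap. These two facts force the anticanonical class of every Fano model to contain a large multiple of $H$.

The argument is a variant of the Noether--Fano method, which Pukhlikov \cite{Pukh-dP} applied to del Pezzo fibrations. The use of inversion of adjunction along fibres comes from Corti \cite{Corti}, Park \cite{Park} and Pukhlikov \cite{Pukh-products}. Separating one very singular divisor from the rest of an anticanonical divisor is also a feature of \cite{SZ}. In our situation the fibres have $\alpha$-invariant less than one, so inversion of adjunction does not apply directly. We get around this by rescaling the fibration according to the valuation under study.

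\subsubsection*{Notation and convention}
We work over $\C$ and follow the terminology of \cite{KM}. A \emph{log Fano pair} is a projective klt pair $(Z,\Delta)$, with $\Delta$ an effective $\Q$-divisor, such that $-(K_Z+\Delta)$ is ample. If $\Delta=0$ we call $Z$ a \emph{Fano variety}. For Weil $\Q$-divisors on a normal projective variety, $M\succeq N$ means that $M-N$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. A \emph{divisorial valuation} is a positive rational multiple of $\ord_E$, for a prime divisor $E$ on some normal birational model.

\section{Valuations and K-stability}
This section collects the facts about thresholds and log discrepancies that we need.

\subsection{Stability thresholds}
\begin{defi}
Let $(Z,\Delta)$ be a log Fano pair of dimension $n$ and put $L=-(K_Z+\Delta)$. For a prime divisor $E$ over $Z$, let $A_{Z,\Delta}(E)$ be its log discrepancy and let
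\[S_{Z,\Delta}(E)=\frac{1}{L^n}\int_0^\infty\vol(L-xE)\,dx.\]
Both functions extend to divisorial valuations by homogeneity. Set
\[\delta(Z,\Delta)=\inf_E\frac{A_{Z,\Delta}(E)}{S_{Z,\Delta}(E)},\qquad
\alpha(Z,\Delta)=\inf_{0\leq N\sim_\Q L}\lct(Z,\Delta;N).\]
\end{defi}

The pair is K-semistable if and only if $\delta(Z,\Delta)\geq 1$ \cite{Fujita,Li,FO,BJ}. The number $S_{Z,\Delta}(E)$ is also the limit, for divisible $N$, of $1/N$ times the average order along $E$ of a basis of $H^0(Z,NL)$ adapted to $\ord_E$ \cite{BJ}. The next estimate is standard; compare \cite[Theorem~3.5]{FO}.

\begin{lm}\label{unstable}
If $L\succeq\tau H$ for a prime divisor $H\subset Z$ and some $\tau>0$, then $\alpha(Z,\Delta)\leq 1/\tau$ and $\delta(Z,\Delta)\leq(n+1)/\tau$.
\end{lm}
\begin{proof}
We have $A_{Z,\Delta}(H)\leq 1$, which gives the first inequality. For $0\leq x\leq\tau$ we have $L-xH\succeq(1-x/\tau)L$, so $\vol(L-xH)\geq(1-x/\tau)^nL^n$. Hence $S_{Z,\Delta}(H)\geq\tau/(n+1)$.
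\end{proof}

The following result is used only for Theorem~\ref{stable}.

\begin{theorem}[{Zhuang \cite[Theorem~1.2 and Corollary~4.14]{Zhuang}}]\label{equivariant}
Let a reductive group $\Gamma$ act on a Fano variety $Z$.
\begin{enumerate}[(i)]
\item If $\delta(Z)<1$, then $\delta(Z)$ is the infimum of $A_Z(E)/S_Z(E)$ over the $\Gamma$-invariant prime divisors $E$ over $Z$.
\item If $A_Z(E)>S_Z(E)$ for all such $E$, then $Z$ is K-polystable.
\end{enumerate}
\end{theorem}

\subsection{Forms and log discrepancies}
Let $K$ be a function field over $\C$. A \emph{$\Q$-form} $\phi$ of $K$ is a formal $r$-th root of a nonzero rational $r$-canonical form. It has a rational order $\ord_E\phi$ along every prime divisor $E$ on every normal model $Z$, and $\divi_Z\phi\sim_\Q K_Z$. For $v=c\ord_E$ put
\[A_\phi(v)=c\,(\ord_E\phi+1).\]
If $Z$ is projective, this is the log discrepancy of $v$ for the pair $(Z,-\divi_Z\phi)$, whose boundary need not be effective. We use three elementary facts.
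\begin{enumerate}[(1)]
\item $A_{g\phi}(v)=A_\phi(v)+v(g)$ for $g\in K^*$.
\item An extension $v'$ of $v$ to a finite extension of $K$ is divisorial, and $A_\phi(v')=A_\phi(v)$ by the ramification formula.
\item The restriction of $v$ to a subfield containing $\C$ is trivial or divisorial. This follows from Abhyankar's inequality and \cite[Lemma~2.45]{KM}.
\end{enumerate}

\begin{lm}\label{inversion}
Let $\Bbbk\subset K$ be function fields. Let $v$ be a divisorial valuation of $K$ whose restriction $u$ to $\Bbbk$ is nontrivial, with valuation ring $\OO\subset\Bbbk$. Let $\mathcal F$ be an integral flat projective $\OO$-scheme with function field $K$ and closed fibre $\overline{\mathcal F}$. Suppose that $\mathcal F$ is smooth over $\OO$ at the centre $\xi$ of $v$, and let $\omega_0$ generate the relative canonical sheaf at $\xi$. Let $\Lambda$ be an effective $\Q$-divisor near $\xi$, not containing the closed fibre, such that $(\overline{\mathcal F},\Lambda|_{\overline{\mathcal F}})$ is log canonical at $\xi$. Then
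\[A_{\omega_0\wedge\eta}(v)\geq A_\eta(u)+v(\Lambda)\]
for every nonzero form $\eta$ of top degree of $\Bbbk$.
\end{lm}
\begin{proof}
By (3), $\OO$ is the local ring of a prime divisor on a smooth variety. By (1) we may assume that $\eta$ has a simple pole along this divisor, so that $A_\eta(u)=0$. Then $A_{\omega_0\wedge\eta}(v)-v(\Lambda)$ is the log discrepancy of $v$ for $(\mathcal F,\overline{\mathcal F}+\Lambda)$. This pair is log canonical at $\xi$ by inversion of adjunction \cite{Kawakita}.
\end{proof}

\section{Pluricanonical forms on a del Pezzo fibration}
In this section $X$ is as in Theorem~\ref{main}. We study the fibres of its projection to $B=\PP^{n-2}$, and then construct the forms announced in the introduction.

\subsection{The fibres}\label{fibres}
For an element $\varepsilon$ of a field of characteristic zero, consider the surface
\[F_\varepsilon\colon(w^2+z^3+xy^5+\varepsilon x^4z=0)\subset\PP(1,1,2,3)\]
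with coordinates $x,y,z,w$, and its points
\[o=(1:0:0:0),\qquad p=(0:1:0:0),\qquad q=(0:0:-1:1).\]
It is a del Pezzo surface of degree one. It is smooth if $\varepsilon\neq 0$, while $F_0$ has a single singular point $o$, of type $E_8$. The anticanonical pencil has base point $q$. Its members are integral curves that are smooth at $q$, namely
\begin{enumerate}[(i)]
\item the curve $D=(x=0)$, whose only singular point is a cusp at $p$;
\item the curves $C_c=(y=cx)$, with affine equation $w^2+z^3+\varepsilon z+c^5=0$.
\end{enumerate}
If $\varepsilon\neq 0$, then $C_c$ has one node when $27c^{10}+4\varepsilon^3=0$ and is smooth otherwise. If $\varepsilon=0$, then every $C_c$ is smooth away from $o$.

The argument for the next lemma is the usual one in degree one; compare \cite{Park,Cheltsov}.

\begin{lm}\label{fibre}
Suppose the ground field is algebraically closed. Let $\Lambda\sim_\Q-K_{F_\varepsilon}$ be effective, and let $Q\neq p$ be a smooth point of $F_\varepsilon$.
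\begin{enumerate}[(i)]
\item The pair $(F_\varepsilon,\Lambda)$ is log canonical at $Q$.
\item If $Q$ is not the node of a curve $C_c$, then $\mult_Q\Lambda\leq 1$. Moreover $(F_\varepsilon,\Lambda+T)$ is log canonical at $Q$ for a smooth curve germ $T$ through $Q$ with general tangent direction.
\end{enumerate}
\end{lm}
\begin{proof}
Choose an anticanonical curve $C$ through $Q$ and write $\Lambda=aC+\Lambda'$, where $C$ is not a component of $\Lambda'$. Then
\[\mult_Q\Lambda'\leq C\cdot\Lambda'=1-a.\]
The pair $(F_\varepsilon,C)$ is log canonical at $Q$, as $C$ is smooth or nodal there. If $a=1$ then $\Lambda=C$. Otherwise $\Lambda'/(1-a)$ has multiplicity at most one at $Q$, so it is log canonical there, and (i) follows by convexity.

If $C$ is smooth at $Q$, then $\mult_Q\Lambda\leq a+(1-a)=1$. So $(\Lambda\cdot T)_Q\leq 1$, and inversion of adjunction gives (ii).
\end{proof}

\subsection{The hypersurface and its generic fibre}
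Put $\Bbbk=\C(B)$ and $K=\C(X)$. The projection $X\dashrightarrow B$ is defined outside the curve $(t_0=\dots=t_{n-2}=0)$. In the chart $t_0=1$ we regard $f$ as an element of $\Bbbk$. Then the generic fibre is $F\setminus D$, where $F$ denotes the surface $F_f$ over $\Bbbk$. A change of chart only rescales $y,z,w$.

\begin{lm}\label{generic}
We have $\Pic(F)=\Z D$. If $\Theta\sim_\Q D$ is an effective $\Q$-divisor on $F$ whose support does not contain $D$, then $(F,\Theta)$ is canonical.
\end{lm}
\begin{proof}
Since $f$ is square free, adjoining $\rho$ with $\rho^{20}=f$ gives a cyclic extension of $\Bbbk$ of degree $20$. Over it, the coordinates $y/\rho^6$, $z/\rho^{10}$, $w/\rho^{15}$ identify $F$ with the constant surface $F_1$. The Galois element $\rho\mapsto-\rho$ acts on $\Pic(F_1)$ as the involution $w\mapsto -w$. The quotient by this involution is $\PP(1,1,2)$, so the invariant classes have rank one. As $D^2=1$, the first claim follows.

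For the second, it is enough to show that $\mult_Q\Theta\leq 1$ at every geometric point $Q$ \cite[Theorem~4.5]{KM}. At $p$ this holds because $D\cdot\Theta=1$. By Lemma~\ref{fibre}, we may now assume that $Q$ is the node of $C=C_c$. Then $27c^{10}+4f^3=0$, so $c\notin\Bbbk$, and $C$ has a Galois conjugate $C'\neq C$. The two curves have the same coefficient $a$ in $\Theta$, and $Q\notin C'$. Write $\Theta=aC+aC'+\Theta'$. Then
\[\mult_Q\Theta=2a+\mult_Q\Theta'\leq 2a+C\cdot\Theta'=1.\qedhere\]
\end{proof}

\begin{lm}\label{Fano}
The variety $X$ is Fano, $-K_X\sim\OO_X(m+n-1)$ and $\Cl(X)=\Z$.
\end{lm}
\begin{proof}
The section $t_0=\dots=t_{n-2}=0$ of the affine cone over $X$ is the $E_8$ singularity. By inversion of adjunction the cone is klt near its vertex, and hence everywhere. The $\C^*$-action on the cone is free outside that section, which has codimension $n-1\geq 2$. So $X$ is klt, and adjunction gives its canonical class. The fibres of the projection to $B$ are integral, and $\Cl(F\setminus D)=0$ by Lemma~\ref{generic}. Therefore $\Cl(X)$ is generated by $\OO_X(1)$.
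\end{proof}

\subsection{Vertical divisors}
A prime divisor $E$ over $X$ is \emph{horizontal} if $\ord_E$ is trivial on $\Bbbk$, and \emph{vertical} otherwise. The horizontal divisors are the prime divisors over the surface $F$. Hence a $\Q$-form $\phi$ of $K$ has a divisor $\divi_F\phi\sim_\Q-D$ on $F$, and this determines $\ord_E\phi$ for every horizontal $E$. Put
\[\kappa(s)=(5s-1)m-n+1.\]

\begin{prop}\label{forms}
Let $\Theta\sim_\Q D$ be an effective $\Q$-divisor on $F$ whose support does not contain $D$. Let $s\in[1/5,1]$ be a rational number with $\kappa(s)>0$, and let $H=(\ell=0)\subset X$ for a nonzero linear form $\ell(t)$. Then there is a $\Q$-form $\phi$ of $K$ such that
\begin{enumerate}[(i)]
\item $\divi_F\phi=-s\Theta-(1-s)D$,
\item $\ord_E\phi\geq 0$ for every vertical divisor $E$ over $X$,
\item $\ord_H\phi\geq\kappa(s)$.
\end{enumerate}
\end{prop}
\begin{proof}
{\bf Step 1.} We define $\phi$. For a divisible integer $d$, the divisor $d\Theta$ is cut out on $F$ by a form of degree $d$. Setting $x=1$, write this form as
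\[P=\sum_{i+2j+3l\leq d,\ l\leq 1}c_{ijl}\,y^iz^jw^l.\]
As $D$ is not a component of $\Theta$, some monomial $y^{i_0}z^{j_0}w^{l_0}$ with $i_0+2j_0+3l_0=d$ occurs. Divide $P$ by its coefficient. Now view the $c_{ijl}$ as homogeneous rational functions of $t_0,\dots,t_{n-2}$, in such a way that $c_{i_0j_0l_0}=1$ and $P$ is homogeneous for the weights of $X$. Its degree is
\[m(6i_0+10j_0+15l_0)=m(5d+i_0).\]
Let $\Omega$ be the contraction of $w^{-1}dy\wedge dz\wedge dt_0\wedge\dots\wedge dt_{n-2}$ with the weighted Euler vector field. It is homogeneous of degree $m+n-1$. Put
\[\gamma=s\Big(5+\frac{i_0}{d}\Big)-1,\qquad\phi=\ell^{\,\gamma m-n+1}\,\frac{\Omega}{P^{s/d}}.\]
Note that $0\leq\gamma\leq 5$, and that the exponent of $\ell$ is at least $\kappa(s)$. The expression $\phi$ has degree zero, so it is a $\Q$-form of $K$. On $F$ the form $dy\wedge dz/w$ has divisor $-D$ and the function $P$ has divisor $d\Theta-dD$. This proves (i).

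Let $E$ be vertical, $v=\ord_E$ and $u=v|_\Bbbk$. After renumbering, the centre of $u$ on $B$ lies in the chart $t_0=1$, where we work from now on. Up to sign, $\Omega$ becomes
\[\omega=\frac{dy\wedge dz}{w}\wedge\eta,\qquad\eta=dt_1\wedge\dots\wedge dt_{n-2}.\]
We have $v(\ell)\geq 0$, and $v(\ell)=1$ if $E=H$. So (ii) and (iii) both follow from
\begin{equation}\label{goal}
A_\omega(v)-\frac{s}{d}\,v(P)\geq 1.
\end{equation}
Set $a=A_\eta(u)$. This is the log discrepancy of $u$ on the smooth variety $B$. As $u$ takes integer values, $a$ is a positive integer. As $(f=0)$ is smooth,
\begin{equation}\label{base}
0\leq u(f)\leq a.
\end{equation}

{\bf Step 2.} We rescale the fibration so that the centre of $v$ avoids the cusp. Put
\[\lambda_0=\max\Big\{\frac{v(y)}{6},\ v(y)-\frac{v(z)}{2},\ v(y)-\frac{v(w)}{3}\Big\},\qquad
\lambda=\min\Big\{\lambda_0,\frac{u(f)}{20}\Big\}.\]
Choose a finite extension $\Bbbk'$ of $\Bbbk$, an extension of $v$ to $K\otimes_\Bbbk\Bbbk'$, and an element $\sigma\in\Bbbk'$ with $v(\sigma)=\lambda$. The extension changes neither $A_\omega(v)$ nor $a$. Let $\OO\subset\Bbbk'$ be the valuation ring. The coordinates
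\[y'=y/\sigma^6,\qquad z'=z/\sigma^{10},\qquad w'=w/\sigma^{15}\]
give the model
\[\mathcal F\colon(w'^2+z'^3+xy'^5+f\sigma^{-20}x^4z'=0)\subset\PP_{\OO}(1,1,2,3).\]
Its closed fibre is $F_\varepsilon$, where $\varepsilon$ is the residue of $f\sigma^{-20}\in\OO$.

Let $\xi$ be the centre of $v$ on $\mathcal F$, a point of the closed fibre which need not be closed. Attach to $x,y',z',w'$, in this order, the numbers
\begin{equation}\label{four}
0,\qquad v(y)-6\lambda,\qquad\frac{v(z)}{2}-5\lambda,\qquad\frac{v(w)}{3}-5\lambda.
\end{equation}
A coordinate is nonzero at $\xi$ exactly when its number is minimal among the four. The second number is smaller than all the others if and only if $\lambda>\lambda_0$. Hence $\xi\neq p$. If $\varepsilon=0$, then $\lambda=\lambda_0$, so the second number is minimal and $\xi\neq o$. In all cases $\xi$ lies in the smooth locus of $F_\varepsilon\setminus\{p\}$.

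Write $P=cP'(y',z',w')$, where $c\in\Bbbk'$ and the coefficients of $P'$ lie in $\OO$, not all in the maximal ideal. One coefficient of $cP'$ is $\sigma^{5d+i_0}$, so
\begin{equation}\label{content}
v(c)\leq(5d+i_0)\lambda.
\end{equation}
Let $\mathcal D=(x=0)\subset\mathcal F$, and let $d\Theta'$ be the divisor on $\mathcal F$ cut out by the homogenisation of $P'$ of degree $d$. The monomials of degree at most one in $w'$ remain linearly independent on the closed fibre. So
\[\Lambda=s\Theta'+(1-s)\mathcal D\]
restricts there to an effective $\Q$-divisor equivalent to $-K_{F_\varepsilon}$. By Lemma~\ref{fibre}(i), this restriction is log canonical at $\xi$.

We have $\omega=\sigma\,(dy'\wedge dz'/w')\wedge\eta$, and the relative form $dy'\wedge dz'/w'$ has divisor $-\mathcal D$. Let $\omega_0$ generate the relative canonical sheaf at $\xi$. Then
\begin{align*}
A_\omega(v)&=\lambda+A_{\omega_0\wedge\eta}(v)-v(\mathcal D),\\
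v(P)&=v(c)+d\,v(\Theta')-d\,v(\mathcal D).
\end{align*}
Together with \eqref{content}, these give
\begin{equation}\label{estimate}
A_\omega(v)-\frac sd\,v(P)\ \geq\ A_{\omega_0\wedge\eta}(v)-v(\Lambda)-\gamma\lambda\ \geq\ a-\gamma\lambda,
\end{equation}
where the second inequality is Lemma~\ref{inversion}. If $\lambda\leq 0$, then \eqref{goal} follows. If $\lambda>0$, then $\gamma\lambda\leq u(f)/4\leq a/4$ by \eqref{base}, so \eqref{goal} follows when $a\geq 2$.

{\bf Step 3.} It remains to treat the case $a=1$ and $\lambda>0$. Here $u(f)=1$ by \eqref{base}. Also $\lambda_0$ is a positive element of $\frac16\Z$, so $\lambda=1/20$ and $\varepsilon\neq 0$. The numbers \eqref{four} are now
\[0,\qquad\frac{10v(y)-3}{10},\qquad\frac{2v(z)-1}{4},\qquad\frac{4v(w)-3}{12}.\]
Since $v(y),v(z),v(w)$ are integers, only the last two of these can coincide. As $\xi\neq p$, it follows that $\xi=o$ or $\xi=q$.

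At $o$, the functions $y'$ and $w'$ restrict to local coordinates on $F_\varepsilon$. Their valuations are positive and lie in $\frac7{10}+\Z$ and $\frac14+\Z$ respectively. At $q$, local coordinates are $xz'/w'$ and $y'z'/w'$. Their valuations are positive and lie in $\frac14+\Z$ and $\frac{19}{20}+\Z$ respectively. In either case, a general $\C$-linear combination $h$ of the two coordinates satisfies $v(h)\geq 1/4$.

Neither $o$ nor $q$ is the node of a curve $C_c$. By Lemma~\ref{fibre}(ii), we may therefore apply Lemma~\ref{inversion} to $\Lambda+(h=0)$. This improves the last term of \eqref{estimate} to
\[a-\gamma\lambda+v(h)\geq 1-\frac{5}{20}+\frac14=1,\]
which proves \eqref{goal}.
\end{proof}

Let $Z$ be a normal projective variety with a birational map $X\dashrightarrow Z$. For a $\Q$-divisor $\Theta$ on $F$, let $\Theta_Z$ be its birational transform, in which the components that are not divisors on $Z$ are omitted. For general $\ell$, the prime divisor $H=(\ell=0)$ is not contracted, and we also write $H$ for its transform on $Z$.

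\begin{cor}\label{gap}
If $\Theta\sim_\Q D$ is effective and its support does not contain $D$, then
\[K_Z+\Theta_Z\succeq(4m-n+1)H.\]
\end{cor}
\begin{proof}
Take the form $\phi$ of Proposition~\ref{forms} with $s=1$. By Lemma~\ref{generic}, it has nonnegative order along the horizontal divisors that are exceptional over $F$. Together with (i), (ii) and (iii), this gives $\divi_Z\phi+\Theta_Z\geq\kappa(1)H$.
\end{proof}

\section{Fano models}
We now prove the two theorems of the introduction.

\subsection{Proof of Theorem~\ref{main}}
The assertions about $X$ itself are Lemma~\ref{Fano}. Let $(Z,\Delta)$ be as in the theorem. Put $L=-(K_Z+\Delta)$ and $\kappa=\kappa(1)=4m-n+1$. The assumption $2m\geq 3n+2$ gives
\[\kappa\geq 5(n+1)\qquad\text{and}\qquad\kappa(s)>0\ \text{ for }s\geq 1/3.\]
We use repeatedly that a nonzero effective $\Q$-divisor on $Z$ is not $\Q$-linearly trivial.

{\bf Step 1.} Every prime divisor $C\neq D$ of $F$ is a divisor on $Z$. Indeed, $C\sim dD$ for some $d\geq 1$ by Lemma~\ref{generic}. If $C_Z=0$, then Corollary~\ref{gap} applied to $C/d$ gives $K_Z\succeq\kappa H$. This is impossible, as $-K_Z=L+\Delta\succeq 0$.

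{\bf Step 2.} Choose an effective $M\sim_\Q L$ such that $(Z,\Delta+M)$ is klt. There is a $\Q$-form $\psi$ with $\divi_Z\psi=-(\Delta+M)$. Define $s\in\Q$ and $\Xi$ by
\[\divi_F\psi=-\Xi-(1-s)D,\]
where $D$ is not a component of $\Xi$. Then $\Xi\sim_\Q sD$. By Step~1, $\Xi$ is effective and $\Xi_Z\leq\Delta+M$.

Let $E$ be the exceptional divisor of the blow up of $F$ at the cusp $p$, with weights $(2,3)$ in the local coordinates $(z,w)$. It has log discrepancy $5$ on $F$, and $\ord_E(D)=6$. As $(Z,\Delta+M)$ is klt,
\[0<A_\psi(\ord_E)\leq 5-6(1-s).\]
Hence $s>1/6$. Applying Corollary~\ref{gap} to $\Theta=\Xi/s$, we obtain
\begin{equation}\label{key}
K_Z+\frac1s\,\Xi_Z\succeq\kappa H.
\end{equation}

{\bf Step 3.} We claim that $s<1/3$. If $s\geq 1$, then \eqref{key} gives
\[0\sim_\Q K_Z+\Delta+M\succeq\kappa H,\]
which is impossible. Suppose that $1/3\leq s<1$, and let $\phi$ be the form given by Proposition~\ref{forms} for $\Theta$ and $s$. The forms $\phi$ and $\psi$ have the same divisor on $F$, hence the same order along every horizontal divisor. Along a vertical divisor of $Z$, the order of $\phi$ is nonnegative and that of $\psi$ is nonpositive. Thus
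\[0\sim_\Q\divi_Z\phi-\divi_Z\psi\geq\kappa(s)H,\]
which is again impossible.

{\bf Step 4.} Every coefficient of $\Xi$ is at most $\Xi\cdot D=s<1/3$, and it equals the coefficient of the same divisor in $\Delta+M$. So no component of $\Xi_Z$ is a component of $\Delta$, and $\Xi_Z\leq M$. Now \eqref{key} gives
\[\Big(\frac1s-1\Big)L\ \sim_\Q\ K_Z+\Delta+\frac1sM\ \succeq\ \kappa H.\]
As $0<1/s-1<5$, we have $L\succeq\tau H$ for some $\tau>\kappa/5$. Lemma~\ref{unstable} completes the proof.\qed

\begin{rmk}
Some lower bound on the coefficients of $\Delta$ is necessary. Take a general $G\in|-rK_X|$, with $r\geq 2$ sufficiently divisible. Then $(X,G)$ is log canonical, and for rational $0<\epsilon<1$ we get
\[\delta\Big(X,\frac{1-\epsilon}{r}G\Big)\geq\frac{\delta(X)}{2\epsilon},\]
which exceeds one for small $\epsilon$.
\end{rmk}

\begin{rmk}
The singularities of $X$ are not canonical, and Theorem~\ref{main} says nothing about the birational classes of smooth Fano varieties. It also does not conflict with the expectation, recorded in \cite[\S11]{survey}, that a uniruled variety is birational to a Mori fibre space with K-stable general fibre. Indeed, $X$ is birational to a Mori fibre space whose general fibre is a smooth del Pezzo surface of degree one.
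\end{rmk}

\subsection{Proof of Theorem~\ref{stable}}
We raise the dimension one step at a time. For a Fano variety $V$ of dimension $n$, put $\mu(V)=(n+1)/\delta(V)$. The computation below is close to that of Zhang and Zhou \cite{ZZ} for projective cones.

\begin{lm}\label{suspension}
Let $V$ be a Fano variety of dimension $n\geq 1$, and let $\epsilon>0$. There is a Fano variety $W$ birational to $V\times\PP^1$ such that
\begin{enumerate}[(i)]
\item $\mu(W)\leq\max\{n+2,\ \mu(V)+\epsilon\}$,
\item $W$ is K-polystable if $\mu(V)+\epsilon<n+2$.
\end{enumerate}
\end{lm}
\begin{proof}
Choose an integer $r>1/\epsilon$ such that $L=-rK_V$ is very ample, and let $R=\bigoplus_{j\geq 0}H^0(V,jL)$. Take a general $g\in R_2$, with zero divisor $G$. Then $G$ is klt and $(V,G)$ is log canonical. Define
\[W=\Proj R[x_+,x_-]/(x_+x_--g),\qquad\deg x_\pm=1.\]
Each chart $(x_\pm\neq 0)$ is the affine cone $\Spec R$, which is klt by \cite[Lemma~3.1]{Kollar-book}. In particular $W$ is birational to $V\times\PP^1$. The complement $W^\circ$ of the two vertices is the hypersurface $x_+x_-=g$ in the total space of $L\oplus L$. Its Cartier divisor $(x_+=0)$ is a line bundle over $G$, so $W$ is also klt along this divisor, by inversion of adjunction. The form $dx_+/x_+$ trivialises the relative canonical sheaf of $W^\circ\to V$. Hence $-rK_W\sim\OO_W(1)$, and $W$ is Fano.

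The group $\Gamma=\C^*\rtimes\Z/2$ acts on $W$: the torus acts on $x_\pm$ with weights $\pm1$, and the involution exchanges them. Let $v$ be a $\Gamma$-invariant divisorial valuation, with restriction $v_0$ to $\C(V)$. Trivialise $L$ at the centre of $v_0$. Invariance gives
\[v\Big(\sum_j c_jx_+^j\Big)=\min_j\{v_0(c_j)+jv(x_+)\},\qquad v(x_+)=v(x_-)=\frac{v_0(G)}{2}.\]
So $v_0$ is nontrivial, hence divisorial, and $v$ has its centre on $W^\circ$. The valuation $v$ is monomial in $x_+$ and a uniformiser of $v_0$. Since $dx_+/x_+$ generates the relative canonical sheaf, $A_W(v)=A_V(v_0)$.

For large $N$, the decomposition
\[H^0(W,\OO_W(N))=R_N\oplus\bigoplus_{j=1}^N\big(x_+^jR_{N-j}\oplus x_-^jR_{N-j}\big)\]
is compatible with the filtration by $v$. Averaging the orders of an adapted basis and letting $N$ tend to infinity, we find
\[rS_W(v)=(n+1)\int_0^1(1-x)^n\Big((1-x)\,rS_V(v_0)+\frac{x}{2}\,v_0(G)\Big)dx.\]
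As $v_0(G)\leq A_V(v_0)$, this gives
\[(n+2)S_W(v)=(n+1)S_V(v_0)+\frac{v_0(G)}{2r}\leq(\mu(V)+\epsilon)A_W(v).\]
If $\delta(W)\geq 1$, then $\mu(W)\leq n+2$. Otherwise Theorem~\ref{equivariant}(i) gives $\mu(W)\leq\mu(V)+\epsilon$. This proves (i), and (ii) follows from Theorem~\ref{equivariant}(ii).
\end{proof}

The hypothesis of Theorem~\ref{stable} is $\mu(V)<n+k+1$. Choose $\epsilon>0$ with
\[\max\{n+k,\mu(V)\}+k\epsilon<n+k+1.\]
Starting from $V_0=V$, apply Lemma~\ref{suspension} $k$ times to obtain Fano varieties $V_1,\dots,V_k$, with $V_j$ birational to $V\times\PP^j$. By (i) and induction,
\[\mu(V_j)\leq\max\{n+j+1,\mu(V)\}+j\epsilon.\]
Hence $\mu(V_{k-1})+\epsilon<n+k+1=\dim V_{k-1}+2$, and $V_k$ is K-polystable by (ii).\qed

\end{document}
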